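# Homeomorphism of chainable plane continua is a universal orbit equivalence relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chang and Gao proved that homeomorphism of continua is Borel bireducible with the universal orbit equivalence relation of Polish group actions. Their proof and its later refinements use infinite-dimensional spaces. We show that chainable continua in the plane already have this complexity. This determines the complexity of homeomorphism for compacta of dimension at most $n$ for every $n\ge1$, and for continua in $\mathbb R^n$ for every $n\ge2$. The main step is the construction of a chainable continuum whose homeomorphism group has a closed subgroup that maps onto every Polish group.

## 1. Introduction

Call an equivalence relation *universal* if it is Borel bireducible with the universal orbit equivalence relation of Polish group actions.

**Previous results.** Zielinski [Z] proved that homeomorphism of compact metric spaces is universal. Chang and Gao [CG1] proved this for path-connected continua, Cieśla [Ci] for locally connected continua, and Krupski and Vejnar [KV] for absolute retracts. All these reductions use infinite-dimensional spaces.

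Krupski and Vejnar note that the exact complexity for compacta of dimension at most $n$ is unknown. To my knowledge, the best lower bounds in finite dimensions place the problem strictly above isomorphism of countable structures. Chang and Gao [CG2] proved this for continua in $[0,1]^n$, $n\ge2$. Dudák and Vejnar [DV] showed that neither locally connected plane continua nor absolute retracts in $\mathbb R^3$ are classifiable by countable structures.

**New results.** An *$\varepsilon$-map* is a continuous map whose fibres have diameter less than $\varepsilon$. A continuum is *chainable* if it admits an $\varepsilon$-map to $[0,1]$ for every $\varepsilon>0$. Nondegenerate chainable continua are one-dimensional.

**Theorem A.** *Homeomorphism of chainable continua in $[0,1]^2$ is universal.*

Both the dimension and the ambient dimension are optimal. Zero-dimensional compacta and compact subsets of $\mathbb R$ are classifiable by countable structures (see [CG2]), so their homeomorphism relations are not universal.

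**Corollary B.** *The following relations are universal.*

1. *Homeomorphism of compacta, or of continua, of dimension at most $n$, for each $n\ge1$.*
2. *Homeomorphism of compacta, or of continua, in $[0,1]^n$, for each $n\ge2$.*
3. *Homeomorphism of locally connected (hence path-connected) continua of dimension at most one.*
4. *Equivalence of closed subsets of $[0,1]^n$ under homeomorphisms of $[0,1]^n$, for each $n\ge4$.*
5. *Homeomorphism of absolute retracts in $\mathbb R^5$.*

The proof rests on the following theorem.

**Theorem C.** *There are a chainable continuum $L$ and a closed subgroup $H\le\operatorname{Homeo}(L)$ that admits a continuous homomorphism onto every Polish group.*

Polish groups with this last property were first constructed by Ding [Di], using metrics on free groups. Ding, Li and Peng [DLP] observed that such groups induce universal orbit equivalence relations. What is new in Theorem C is the realization on a one-dimensional space.

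**Outline.** Section 3 constructs integer-valued length functions on a free group that control homomorphisms into arbitrary Polish groups. It uses Fox's derivations [Fo]. Because the lengths are integers, they are detected by actions on zero-dimensional spaces. Section 4 transfers these actions to chainable continua, by a Fraïssé construction in the spirit of Irwin–Solecki [IS] and Kubiś [Ku]. Section 5 proves Theorem C. Section 6 codes closed subsets of $H$ by chainable continua, and Section 7 completes the proofs.

## 2. Conventions and quoted facts

Let $I=[0,1]$. Let $Q=I^{\mathbb N}$, with metric $\sup_{n\ge0}2^{-n}|x_n-y_n|$ and constant sequences $\bar0,\bar1$. Finite products carry the maximum metric. For compact $X$, the group $\operatorname{Homeo}(X)$ carries the uniform metric $d$, and $K(X)$ is the hyperspace of nonempty compact subsets. Standard facts from descriptive set theory can be found in [Ke, Ga].

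We use Zielinski's theorem in the following form: homeomorphism on $K(Q)$ and the orbit relation of $\operatorname{Homeo}(Q)$ on $K(Q)$ are both universal ([Z]; see also [CG1, §2]). Thus only the lower bounds in Theorem A and Corollary B need proof.

Say that $X$ is *chainable from $a$ to $b$* if for every $\varepsilon$ there is an $\varepsilon$-map $X\to I$ with $a\mapsto0$ and $b\mapsto1$. In that case no proper subcontinuum contains both $a$ and $b$, because a subcontinuum containing them meets every fibre of these maps.

**Concatenation.** Suppose $X$ consists of disjoint compacta $X_1,\dots,X_k$ and disjoint arcs, where the $i$-th arc joins $b_i\in X_i$ to $a_{i+1}\in X_{i+1}$ and otherwise misses all the $X_j$. Suppose each $X_i$ has an $\varepsilon$-map to $I$ with $a_i\mapsto0$ and $b_i\mapsto1$. Placing the intervals end to end gives an $\varepsilon$-map $X\to I$ with $a_1\mapsto0$ and $b_k\mapsto1$.

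We use these classical facts about the pseudo-arc $P$; see the survey [Le].

* **(P1)** Every nondegenerate subcontinuum of $P$ is a pseudo-arc. In particular, $P$ contains no arc.
* **(P2)** $P$ has uncountably many composants, and they are dense and pairwise disjoint. Two points lie in different composants exactly when no proper subcontinuum contains both.
* **(P3)** If $a$ and $b$ lie in different composants, then $P$ is chainable from $a$ to $b$ (Bing [Bi]).
* **(P4)** Every chainable continuum is a continuous image of $P$ (Mioduszewski [Mi]).

*PL* means continuous and piecewise linear with finitely many pieces, with rational breakpoints and rational values at them. We use the mountain climbing theorem (see [Wh]).

* **(MC)** If PL maps $p,q:I\to I$ fix $0$ and $1$, then $pa=qb$ for some PL maps $a,b:I\to I$ fixing $0$ and $1$.

Equivalently, $(0,0)$ and $(1,1)$ lie in one component of the rational polyhedron $\{(x,y):p(x)=q(y)\}$. Constant pieces are allowed: approximate by maps without them and take a Hausdorff limit of connecting paths.

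## 3. Length functions on a free group

Let $F$ be the free group on $S=\{s_{m,i}:m,i\ge1\}$, with word length $|\cdot|$. The letters in $S_m=\{s_{m,i}:i\ge1\}$ have *level* $m$. Put
$$T_m=\{s_{j,i}:j,i<m\},\qquad F_m=\langle T_m\rangle .$$
The sets $T_m$ are finite and increase to $S$. Let $r_m:F\to F_m$ be the retraction that kills all letters outside $T_m$.

An *atom of level $m$* is an element $ts^{\pm1}t^{-1}$ with $s\in S_m$ and $t\in F_m$. We call $s$ its *core* and $t$ its *conjugator*. Let $V_m$ be the subgroup generated by the atoms of level at least $m$.

For $j\ge m$, conjugation by $F_m$ permutes the atoms of level $j$. Hence $F_m$ normalizes $V_m$. Also, $r_m$ kills $V_m$.

Let $\ell_m(w)$ be the least $n\ge0$ for which
$$w=v_0x_1v_1\cdots x_nv_n,\qquad x_i\in S^{\pm1},\quad v_i\in V_{m+1}.\tag{1}$$
The function $\ell_m$ is symmetric and subadditive. It is at most $1$ on letters and vanishes on $V_{m+1}$. Define recursively
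$$B_m=m+\sum_{j<m}j(2B_j+1).$$

**Proposition 3.1.** *Suppose $\ell_m(w)\le m$ for all $m$. Then any shortest expression of $w$ as a product of atoms has, for each $m$, at most $\ell_m(w)$ factors of level $m$, and their conjugators have length at most $B_m$.*

For a letter $s$, let $\nu(s)$ be the least $n$ with $s\in T_n$. It exceeds the level of $s$. Put $W_s=V_{\nu(s)}$, and let $\mathbb Z[F/W_s]$ be the free abelian group on the left cosets of $W_s$. Since $F$ is free, there is a unique map $D_s:F\to\mathbb Z[F/W_s]$ with
$$D_s(uv)=D_s(u)+uD_s(v),\qquad D_s(s)=[W_s],\qquad D_s(s')=0\quad(s'\in S\setminus\{s\}).$$

For an atom $a=txt^{-1}$ of level $j$, where $x\in S_j^{\pm1}$, we have
$$D_s(a)=(1-a)D_s(t)+tD_s(x).$$
The first term vanishes. Indeed, if $s\notin T_j$ then $D_s(t)=0$. If $s\in T_j$, then $j\ge\nu(s)$, and $D_s(t)$ is a combination of cosets $uW_s$ with $u\in F_j$. The atom $a$ fixes each such coset, because $u^{-1}au\in V_j\subseteq W_s$.

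Consequently, for any product of atoms $w=a_1\cdots a_N$ with $a_i=t_is_i^{\epsilon_i}t_i^{-1}$,
$$D_s(w)=\sum_{i:\,s_i=s}\epsilon_i[g_iW_s],\qquad
g_i=\begin{cases}a_1\cdots a_{i-1}t_i&\text{if }\epsilon_i=1,\\ a_1\cdots a_{i-1}t_is_i^{-1}&\text{if }\epsilon_i=-1.\end{cases}\tag{2}$$

**Lemma 3.2.** *For a shortest expression, no two terms in (2) cancel.*

*Proof.* We use induction on $N$. Suppose $i<k$, $s_i=s_k=s$, $\epsilon_i=-\epsilon_k$ and $g_iW_s=g_kW_s$. Let $m$ be the level of $s$, let $n=\nu(s)$, and put $u=a_{i+1}\cdots a_{k-1}$.

According to the sign of $\epsilon_i$, the element $g_i^{-1}g_k$ is $st_i^{-1}ut_ks^{-1}$ or $t_i^{-1}ut_k$. Since $s$ and $t_i$ normalize $V_n$, in both cases
$$u\in V_n\,t_it_k^{-1}.\tag{3}$$
So $u$ is a product of atoms of level at least $n$ and elements of $T_m^{\pm1}$. By (2), $D_{s'}(u)=0$ for every letter $s'\notin T_m$ of level less than $n$.

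The expression $a_{i+1}\cdots a_{k-1}$ is itself shortest, so by induction it has no cancellation. Therefore each of its factors has level at least $n$ or has its core in $T_m$. A factor of the second kind lies in $F_m$. Move these factors to the right, conjugating the others as they pass. This gives
$$u=b_1\cdots b_p\,c_1\cdots c_q,\qquad p+q=k-i-1,$$
where the $b$'s are atoms of level at least $n$ and the $c$'s are atoms lying in $F_m$.

Put $c=c_1\cdots c_q$. Applying $r_m$ to (3) gives $c=t_it_k^{-1}$, and hence $a_ica_k=c$. Therefore
$$a_iua_k=(a_ib_1a_i^{-1})\cdots(a_ib_pa_i^{-1})\,c_1\cdots c_q .$$
Since $a_i\in F_n$, every factor on the right is an atom. We have shortened the expression for $w$ by two factors, a contradiction. ∎

*Proof of Proposition 3.1.* Fix $m$ and take (1) with $n=\ell_m(w)$. Expand each $v_i$ into atoms of level greater than $m$, and apply (2) to the resulting expression. This shows two things.

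* $\sum_{s\in S_m}\|D_s(w)\|_1\le\ell_m(w)$.
* If $s\in S_m$ and $gW_s$ lies in the support of $D_s(w)$, then $|r_m(g)|\le\ell_m(w)\le m$.

For the second statement, note that $r_m$ kills $W_s$ and every $v_i$.

Now let $w=a_1\cdots a_N$ be a shortest expression. By Lemma 3.2 and the first statement, it has at most $\ell_m(w)$ factors of level $m$. If $a_i$ is one of them, Lemma 3.2 and the second statement give
$$|r_m(a_1\cdots a_{i-1})\,t_i|=|r_m(g_i)|\le m.$$
The map $r_m$ kills atoms of level at least $m$ and does not increase word length. By induction on $m$,
$$|r_m(a_1\cdots a_{i-1})|\le\sum_{j<m}j(2B_j+1).$$
Hence $|t_i|\le B_m$. ∎

**Proposition 3.3.** *Let $X$ be a compact metric space and $\rho:F\to\operatorname{Homeo}(X)$ a homomorphism such that*

* *(a) $\sup_{s\in S_j}d(\rho(s),\mathrm{id})\to0$ as $j\to\infty$;*
* *(b) $d(\rho(w),\mathrm{id})\ge\min\{1,\ell_m(w)/m\}$ for all $w$ and $m$.*

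*Then $H=\overline{\rho(F)}$ admits a continuous homomorphism onto every Polish group.*

*Proof.* Let $G$ be a Polish group. Let $\|g\|$ be the distance from $g$ to $1$ in a compatible left-invariant metric. This function is symmetric and subadditive.

We define a homomorphism $\pi:F\to G$ level by level. Let $U_1=G$, and map $S_1$ onto a dense subset of $G$. For $m\ge2$, the map $\pi$ is already defined on $F_m$. Choose an open neighbourhood $U_m$ of $1$ such that
$$\|\pi(t)\,g\,\pi(t)^{-1}\|\le 2^{-m}/m\qquad(g\in U_m,\ t\in F_m,\ |t|\le B_m).$$
This is possible because only finitely many $t$ are involved. Map $S_m$ onto a dense subset of $U_m$.

Suppose $d(\rho(w),\mathrm{id})<1/k$, where $k\ge1$ is an integer. By (b), $\ell_m(w)<m/k$ for all $m$. In particular, $\ell_m(w)=0$ for $m\le k$. Proposition 3.1 gives
$$\|\pi(w)\|\le\sum_{m>k}m\cdot2^{-m}/m=2^{-k}.$$
Thus $\rho(w)\mapsto\pi(w)$ is a well-defined continuous homomorphism on $\rho(F)$. Polish groups are complete in their two-sided uniformity, so it extends to a continuous homomorphism $\theta:H\to G$. The range of $\theta$ is dense.

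Let $O\subseteq H$ be open and $h\in O$. By (a), $h\rho(S_m)\subseteq O$ for large $m$, so $\overline{\theta(O)}\supseteq\theta(h)U_m$. Hence preimages under $\theta$ of closed nowhere dense sets are nowhere dense. By Baire's theorem, $\theta(H)$ is nonmeagre. It is an analytic subgroup, so it is open by Pettis's theorem, and therefore closed. Thus $\theta(H)=G$. ∎

## 4. From zero-dimensional actions to chainable continua

**Proposition 4.1.** *Let $F$ act by homeomorphisms on a nonempty zero-dimensional compact metric space $Z$. Let $f:Z\to I\cap\mathbb Q$ be locally constant, and let $\varepsilon>0$ be rational. Assume that*

* *(i) $|f(sz)-f(z)|\le\varepsilon$ for all $s\in S$ and $z\in Z$;*
* *(ii) each locally constant function on $Z$ is $S_j$-invariant for all sufficiently large $j$.*

*Then there are a continuum $Y\subseteq Q$, chainable from $\bar0$ to $\bar1$, and an action of $F$ on $Y$ by homeomorphisms fixing $\bar0$ and $\bar1$, such that*

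* *(a) $|(sy)_0-y_0|\le\varepsilon$ for all $s\in S$ and $y\in Y$;*
* *(b) $\sup_{s\in S_j}d(s,\mathrm{id}_Y)\to0$ as $j\to\infty$;*
* *(c) there is an equivariant map $\iota:Z\to Y$ with $\iota(z)_0=f(z)$.*

We build $Y$ as an inverse limit of intervals. In each interval, a point $z\in Z$ is represented by a path starting at the intended image of $z$. Recording these paths makes amalgamation possible.

### 4.1. Paths

For PL maps $\alpha,\beta:I\to I$, write $\alpha\preceq\beta$ if $\alpha u=\beta v$ for some PL maps $u,v:I\to I$ with $u(0)=v(0)=0$ and $u$ onto. By restricting to an initial interval and rescaling, we may also arrange $u(1)=1$. If $\alpha\preceq\beta$, then $\alpha(0)=\beta(0)$, and $p\alpha\preceq p\beta$ for every PL map $p:I\to I$.

The relation $\preceq$ is transitive. To see this, let $\alpha u=\beta v$ and $\beta u'=\gamma v'$ as above, with $u'(1)=1$. Choose a PL map $\hat v:I\to I$ with $\hat v(t)=v(2t)$ for $t\le1/2$ and $\hat v(1)=1$. By (MC), $\hat va=u'b$ for some $a,b$ fixing $0$ and $1$. Stop at the first time that $a=1/2$, and rescale. We obtain PL maps $a',b'$ with $va'=u'b'$, $a'(0)=b'(0)=0$ and $a'$ onto. Then $\alpha ua'=\gamma v'b'$, so $\alpha\preceq\gamma$.

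For PL surjections $p,q:I\to I$, let $R(p,q)=\{(x,y):p(x)=q(y)\}$. A point of this polyhedron *lies over* the common value $p(x)=q(y)$.

**Lemma 4.2.** *One component $R^*(p,q)$ of $R(p,q)$ contains all rational points lying over $0$ or $1$. It contains a PL path both of whose coordinates are onto.*

*Proof.* Rational points over $0$ and over $1$ exist. Let $(x_0,y_0)$ and $(x_1,y_1)$ be any such points, respectively. Choose PL surjections $\lambda,\mu:I\to I$ running from $x_0$ to $x_1$ and from $y_0$ to $y_1$. By (MC), $p\lambda a=q\mu b$ for some $a,b$ fixing $0$ and $1$. The path $(\lambda a,\mu b)$ joins the two points in $R(p,q)$, and both its coordinates are onto. ∎

### 4.2. A category with amalgamation

An *object* is a family $\gamma=(\gamma_z)_{z\in Z}$ of PL surjections $I\to I$ such that $z\mapsto\gamma_z$ is locally constant. A *morphism* $p:\delta\to\gamma$ is a PL map $p:I\to I$ that fixes $0$ and $1$ and satisfies $\gamma_z\preceq p\delta_z$ for all $z$.

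Morphisms compose, by transitivity of $\preceq$. There are countably many objects and morphisms, since $Z$ is compact and has countably many clopen sets.

**Lemma 4.3.** *Let $\delta^1,\delta^2$ be objects, and let $R\subseteq I^2$ be a connected rational polyhedron containing $(0,0)$ and $(1,1)$. Suppose that for each $z$ there is a PL path $\alpha^z=(\alpha^z_1,\alpha^z_2)$ in $R$ with $\delta^i_z\preceq\alpha^z_i$ for $i=1,2$. Then there are an object $\eta$ and morphisms $c_i:\eta\to\delta^i$ with $(c_1,c_2)(I)\subseteq R$.*

*Proof.* Make all choices depend only on the pair $(\delta^1_z,\delta^2_z)$, which is locally constant and takes finitely many values. Choose a PL path $c=(c_1,c_2)$ in $R$ from $(0,0)$ to $(1,1)$ that contains each $\alpha^z$ as a subpath. Thus $c\lambda_z=\alpha^z$ for an increasing affine map $\lambda_z:I\to I$. Let $\eta_z$ be a PL surjection with $\eta_z(t)=\lambda_z(2t)$ for $t\le1/2$. Then $\delta^i_z\preceq\alpha^z_i\preceq c_i\eta_z$. ∎

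**Lemma 4.4.** *Given morphisms $p_i:\delta^i\to\gamma$ for $i=1,2$, there are an object $\eta$ and morphisms $c_i:\eta\to\delta^i$ with $p_1c_1=p_2c_2$.*

*Proof.* Fix $z$ and put $\xi_i=p_i\delta^i_z$. These maps are onto. Write $\gamma_zu_i=\xi_iv_i$, where $u_i$ fixes $0$ and $1$, and $v_i(0)=0$. By (MC), $u_1a_1=u_2a_2$ for some $a_1,a_2$ fixing $0$ and $1$.

The path $(v_1a_1,v_2a_2)$ starts at $(0,0)$ and lies in $R(\xi_1,\xi_2)$. It passes through a rational point over $1$, because $\gamma_zu_1a_1$ is onto. Hence $(0,0)\in R^*(\xi_1,\xi_2)$. By Lemma 4.2, there is a PL path $(b_1,b_2)$ in $R(\xi_1,\xi_2)$ that starts at $(0,0)$ and has both coordinates onto.

Put $\alpha^z=(\delta^1_zb_1,\delta^2_zb_2)$. Then $\delta^i_z\preceq\alpha^z_i$. The path $\alpha^z$ lies in $R(p_1,p_2)$ and passes through a rational point over $1$, so it lies in $R^*(p_1,p_2)$. This component also contains $(0,0)$ and $(1,1)$. Apply Lemma 4.3 to it. ∎

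### 4.3. Proof of Proposition 4.1

Let $\gamma^0_z$ run linearly from $f(z)$ to $0$ on $[0,1/2]$, and from $0$ to $1$ on $[1/2,1]$. Starting from $\gamma^0$, construct an inverse sequence of objects $\gamma^n$, with bonding morphisms $p^k_n:\gamma^k\to\gamma^n$, that has the following property.

> **(E)** For each morphism $q:\delta\to\gamma^n$ and all sufficiently large $k$, there is a morphism $r:\gamma^k\to\delta$ with $qr=p^k_n$.

To do this, schedule each of the countably many morphisms into $\gamma^n$ at some stage $k\ge n$. At that stage, amalgamate it with $p^k_n$ by Lemma 4.4 to obtain $\gamma^{k+1}$.

Let
$$Y=\{y\in Q:y_n=p^{n+1}_n(y_{n+1})\text{ for all }n\},\qquad \iota(z)=(\gamma^n_z(0))_n\in Y .$$
The coordinate projections show that the continuum $Y$ is chainable from $\bar0$ to $\bar1$. Also $\iota(z)_0=f(z)$.

For $s\in S$ and an object $\delta$, define the object $s^*\delta$ by $(s^*\delta)_z=\delta_{sz}$. This is an automorphism of the category that leaves the underlying PL maps of morphisms unchanged. So the sequence $(s^*\gamma^n)$, with the same bonding maps, also satisfies (E).

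**Claim.** *Given morphisms $c_1:\eta\to\gamma^n$ and $c_2:\eta\to s^*\gamma^n$, there is $\hat s\in\operatorname{Homeo}(Y)$ fixing $\bar0$ and $\bar1$ such that*
$$\hat s\iota(z)=\iota(sz)\quad(z\in Z),\qquad (y_n,(\hat sy)_n)\in(c_1,c_2)(I)\quad(y\in Y).$$

By (E), choose $k_0>n$ and $r:\gamma^{k_0}\to\eta$ with $c_1r=p_n^{k_0}$. Put $k_{-1}=n$ and $q_0=c_2r$. Apply (E) alternately to the two sequences. This yields $k_0<k_1<\cdots$ and morphisms
$$q_i:\gamma^{k_i}\to s^*\gamma^{k_{i-1}}\quad(i\text{ even}),\qquad q_i:s^*\gamma^{k_i}\to\gamma^{k_{i-1}}\quad(i\text{ odd}),$$
with $q_iq_{i+1}=p^{k_{i+1}}_{k_{i-1}}$.

The formulas $(\hat sy)_{k_{i-1}}=q_i(y_{k_i})$ for even $i$ define a continuous map $\hat s:Y\to Y$. The same formulas for odd $i$ define its inverse. Morphisms fix $0$ and $1$ and respect initial points of paths. So $\hat s$ fixes $\bar0$ and $\bar1$, and $\hat s\iota(z)=\iota(sz)$. Finally, $(y_n,(\hat sy)_n)=(c_1,c_2)(r(y_{k_0}))$. This proves the claim.

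We now choose $\hat s$ for each $s\in S_j$.

* Suppose $s^*\gamma^n=\gamma^n$ for some $n\le j$. Take the largest such $n$, and apply the claim with $\eta=\gamma^n$ and $c_1=c_2=\mathrm{id}$. Then $\hat s$ preserves the coordinates $0,\dots,n$.
* Otherwise, apply Lemma 4.3 to $\gamma^0$ and $s^*\gamma^0$, with $R=\{(x,y)\in I^2:|x-y|\le\varepsilon\}$ and $\alpha^z=(\gamma^0_z,\gamma^0_{sz})$. These paths lie in $R$ by (i). Then apply the claim with $n=0$.

Since $F$ is free, these choices define an action. It satisfies (a) and (c). Given $n$, hypothesis (ii) shows that for all large $j$, every $s\in S_j$ falls under the first case and $\hat s$ preserves the coordinates $0,\dots,n$. This gives (b). ∎

## 5. Proof of Theorem C

We prove the theorem with an additional property:

> **(∗)** $L$ is chainable from a point $e_0$ to a point $e_1$, and $H$ fixes both points.

For $m\ge1$, let $Z_m$ be the set of functions $\varphi:F\to\{0,\frac1m,\dots,1\}$ satisfying
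$$|\varphi(g)-\varphi(h)|\le\ell_m(g^{-1}h)/m\qquad(g,h\in F).$$
It is compact and zero-dimensional in the product topology. The group $F$ acts on it by $(w\varphi)(g)=\varphi(w^{-1}g)$. Put $f_m(\varphi)=\varphi(1)$.

Hypothesis (i) of Proposition 4.1 holds with $\varepsilon=1/m$. For (ii), note that a locally constant function depends on finitely many coordinates $g$. For large $j>m$, these all lie in $F_j$. If $s\in S_j$, then $g^{-1}s^{-1}g\in V_{m+1}$, and so $(s\varphi)(g)=\varphi(g)$.

Let $Y_m$ and $\iota_m$ be given by Proposition 4.1. The function $\varphi_m=\min\{1,\ell_m/m\}$ belongs to $Z_m$. The point $y=\iota_m(\varphi_m)$ satisfies
$$y_0=0,\qquad (wy)_0=\min\{1,\ell_m(w)/m\}\quad(w\in F).\tag{4}$$

In $I\times Q\times I$, put
$$L_m=\{(y_0,\;y/m,\;1/m):y\in Y_m\},\qquad L_\infty=I\times\{\bar0\}\times\{0\}.$$
Join $L_m$ to $L_{m+1}$ by a straight segment, between the copies of $\bar1$ if $m$ is odd and between the copies of $\bar0$ if $m$ is even. Let $L$ be the union of the sets $L_m$, these segments, and $L_\infty$. Since $L_m\to L_\infty$ in the Hausdorff metric, $L$ is a continuum.

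Let $e_0$ be the copy of $\bar0$ in $L_1$, and let $e_1=(1,\bar0,0)$. For odd $m$, consider the part of $L$ where the third coordinate is at most $1/m$. On this part, the first coordinate has fibres of diameter at most $1/m$. It sends the copy of $\bar0$ in $L_m$ to $0$, and it sends $e_1$ to $1$. Concatenating with $L_1,\dots,L_{m-1}$ shows that $L$ is chainable from $e_0$ to $e_1$.

Let $F$ act on each $L_m$ as it does on $Y_m$, and trivially on the rest of $L$. Each letter moves points of $L_m$ by at most $1/m$, so it acts as a homeomorphism of $L$. We obtain a homomorphism $\rho:F\to\operatorname{Homeo}(L)$.

The same estimate for large $m$, together with Proposition 4.1(b) for the finitely many remaining $m$, gives condition (a) of Proposition 3.3. Equation (4) gives condition (b). Hence $H=\overline{\rho(F)}$ satisfies Theorem C and (∗). ∎

## 6. Coding closed subsets of $H$

Let $\operatorname{Cl}(H)$ be the Effros Borel space of nonempty closed subsets of $H$. From now on, regard $L$ as a subspace of $Q$.

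**Proposition 6.1.** *There is a Borel map $A\mapsto X_A$ from $\operatorname{Cl}(H)$ to the chainable continua in $Q\times Q\times I$ such that $X_A$ and $X_{A'}$ are homeomorphic if and only if $A'=hA$ for some $h\in H$.*

The space $X_A$ consists of a Cantor set of copies of $L$, with each gap filled by a copy of one fixed continuum $M$. The position of each copy of $M$ records an element of $A$.

### 6.1. The continuum $M$

By (P4), there are a pseudo-arc $P\subseteq Q$ and a continuous surjection $q:P\to L$. Choose points $y_0,y_\infty\in P$ with $q(y_0)=e_1$ and $q(y_\infty)=e_0$. (In this section, subscripts on $y$ index points of $P$.)

Replace $P$ by a minimal subcontinuum containing these two points. It is still a pseudo-arc by (P1). It still maps onto $L$, since no proper subcontinuum of $L$ contains $e_0$ and $e_1$. Now $y_0$ and $y_\infty$ lie in different composants. By (P2), choose a dense sequence $y_1,y_2,\dots$ in $P$ such that $y_0,y_1,\dots,y_\infty$ lie in pairwise different composants.

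Fix $0=t_0<t_1<\cdots$ converging to $t_\infty<1$. Define $M\subseteq P\times I$ by
$$M=\big(P\times\{t_1,t_2,\dots,t_\infty\}\big)\ \cup\ \bigcup_{0\le k<\infty}\big(\{y_k\}\times[t_k,t_{k+1}]\big)\ \cup\ \big(\{y_\infty\}\times[t_\infty,1]\big).$$

The part $M^\circ$ of $M$ over $[t_1,t_\infty]$ is chainable from $(y_0,t_1)$ to $(y_\infty,t_\infty)$. Indeed, given $\varepsilon$, choose $N\ge1$ with $t_\infty-t_N<\varepsilon$. On $P\times\{t_k\}$ for $1\le k<N$, use an $\varepsilon$-map of $P$ with $y_{k-1}\mapsto0$ and $y_k\mapsto1$. On the part over $[t_N,t_\infty]$, project to $P$ and use an $\varepsilon$-map with $y_{N-1}\mapsto0$ and $y_\infty\mapsto1$. These maps exist by (P3). Now concatenate.

### 6.2. The continuum $X_A$

Let $C\subseteq I$ be the middle-thirds Cantor set. A *gap* is a component $J$ of $I\setminus C$. Let $|J|$ be its length, and let $\lambda_J:I\to\overline J$ be the increasing affine bijection.

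By the Kuratowski–Ryll-Nardzewski theorem, there are Borel maps $a_n:\operatorname{Cl}(H)\to H$, $n\ge1$, such that $\{a_n(A)\}$ is a dense subset of $A$. List them so that each map occurs infinitely often. For a gap $J$ of length $3^{-n}$, put $h_J=a_n(A)$. An open interval meeting $C$ contains gaps of length $3^{-n}$ for all large $n$. Hence:

> **(D)** For every open interval $O$ meeting $C$, the set $\{h_J:J\subseteq O\}$ is dense in $A$.

Define embeddings $\mu_J:M\to L\times Q\times I$ by
$$\mu_J(y,t)=\big(h_Jq(y),\ \ t(1-t)|J|\,y,\ \ \lambda_J(t)\big),$$
and put
$$X_A=\big(L\times\{\bar0\}\times C\big)\cup\bigcup_J\mu_J(M).$$
By (∗), the set $\mu_J(M)$ meets $L\times\{\bar0\}\times C$ exactly in the two points $(e_1,\bar0,\inf J)$ and $(e_0,\bar0,\sup J)$.

The set $\mu_J(M)$ depends continuously on $h_J$ and lies within distance $|J|$ of $L\times\{\bar0\}\times C$. So $X_A$ is compact and depends continuously on the family $(h_J)_J$ in the product topology. In particular, $A\mapsto X_A$ is Borel. The third coordinate $\tau:X_A\to I$ is onto and has connected fibres, so $X_A$ is a continuum.

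To see that $X_A$ is chainable, fix $\varepsilon>0$. Choose $n$ with $3^{-n}<\varepsilon$, and an $\varepsilon$-map $g:L\to I$ with $g(e_0)=0$ and $g(e_1)=1$. Let $[c,c']$ be one of the $2^n$ intervals at stage $n$ of the construction of $C$. On $\tau^{-1}[c,c']$, the map $(x,y,t)\mapsto g(x)$ is an $\varepsilon$-map. It sends $(e_0,\bar0,c)$ to $0$ and $(e_1,\bar0,c')$ to $1$. Concatenate these blocks with the sets $\mu_J(M^\circ)$ in the intervening gaps.

In what follows, $h'_J$, $\mu'_J$ and $\tau'$ denote the data belonging to $A'$.

### 6.3. Translates give homeomorphic continua

Suppose $A'=hA$ with $h\in H$. We construct an order-preserving bijection $\sigma$ of the set of gaps by back-and-forth. At step $n$, we match a new pair $J,\sigma J$ with
$$d(hh_J,h'_{\sigma J})<1/n .$$
This is possible in both directions by (D), because the gaps in the required order position include all gaps in some open interval meeting $C$. The bijection $\sigma$ is induced by an increasing homeomorphism $\psi$ of $I$ that preserves $C$ and is affine on each gap.

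Define a bijection $\Phi:X_A\to X_{A'}$ by
$$\Phi(x,\bar0,c)=(hx,\bar0,\psi(c))\quad(c\in C),\qquad \Phi\circ\mu_J=\mu'_{\sigma J}.$$
The formulas agree on overlaps, since $h$ fixes $e_0$ and $e_1$.

Compare $\Phi$ with the continuous map $\Psi(x,y,t)=(hx,\bar0,\psi(t))$ from $X_A$ to $Q\times Q\times I$. They agree over $C$. Over a gap $J$, they differ by at most
$$\max\{d(hh_J,h'_{\sigma J}),\ |\sigma J|\},$$
and this exceeds a given positive number for only finitely many $J$. Replacing $\Psi$ by $\Phi$ over finitely many gaps gives a continuous map. So $\Phi$ is a uniform limit of continuous maps, and hence a homeomorphism.

### 6.4. Homeomorphic continua come from translates

Let $\Phi:X_A\to X_{A'}$ be a homeomorphism. The nondegenerate fibres of $\tau$, and of $\tau'$, are those over the compact totally disconnected set
$$E=C\cup\{\lambda_J(t_k):J\text{ a gap},\ 1\le k\le\infty\}.$$

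*Step 1: $\Phi$ maps fibres onto fibres.* Let $U$ be the open set of points of $X_A$ that have an open neighbourhood homeomorphic to $\mathbb R$. Clearly $U\supseteq\tau^{-1}(I\setminus E)$.

The set $U$ misses each pseudo-arc $\mu_J(P\times\{t_k\})$. Indeed, every neighbourhood of a point of this pseudo-arc contains a nondegenerate subcontinuum of it, and by (P1) that subcontinuum is not an arc. The union of these pseudo-arcs is dense in $\tau^{-1}(E)$, because every $h_Jq$ maps onto $L$. Therefore $X_A\setminus U=\tau^{-1}(E)$.

The components of this set are exactly the nondegenerate fibres. The same holds in $X_{A'}$, so $\Phi$ maps fibres onto fibres. Since $\tau$ and $\tau'$ are quotient maps, $\tau'\Phi=\psi\tau$ for a homeomorphism $\psi$ of $I$ with $\psi(E)=E$.

*Step 2: the form of $\psi$.* The set $C$ is the set of condensation points of $E$, so $\psi(C)=C$. Thus $\psi$ induces a permutation $\sigma$ of the gaps. Each set $E\cap J$ has order type $\omega+1$. It follows that $\psi$ is increasing and that
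$$\psi(\lambda_J(t_k))=\lambda_{\sigma J}(t_k)\qquad(1\le k\le\infty).$$

*Step 3: rigidity in the gaps.* By Step 2, the map $(\mu'_{\sigma J})^{-1}\Phi\mu_J$ is a homeomorphism of $M$. For $1\le k<\infty$, it preserves $P\times\{t_k\}$ and $\{y_k\}\times[t_k,t_{k+1}]$, so it fixes their common point $(y_k,t_k)$. These points accumulate at every point of $P\times\{t_\infty\}$. Hence
$$\Phi\mu_J(y,t_\infty)=\mu'_{\sigma J}(y,t_\infty)\qquad(y\in P).\tag{5}$$

*Step 4: recovering the translation.* Since $\psi(0)=0$, there is $h\in\operatorname{Homeo}(L)$ with $\Phi(x,\bar0,0)=(hx,\bar0,0)$ for all $x\in L$. The point $\mu_J(y,t_\infty)$ lies within distance $\sup J$ of $(h_Jq(y),\bar0,0)$. Compare first coordinates in (5). By uniform continuity of $\Phi$ and surjectivity of $q$,
$$d(hh_J,h'_{\sigma J})\to0\qquad\text{as }\sup J\to0 .$$

Let $a\in A$. By (D), there are gaps $J_n$ with $\sup J_n\to0$ and $h_{J_n}\to a$. Then $h'_{\sigma J_n}\to ha$. Since $A'$ is closed in $\operatorname{Homeo}(L)$, we get $ha\in A'$. Thus $hA\subseteq A'$, and $h=(ha)a^{-1}\in H$.

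The same argument for $\Phi^{-1}$ gives $h^{-1}A'\subseteq A$. So $A'=hA$, and Proposition 6.1 is proved. ∎

## 7. Proofs of Theorem A and Corollary B

Bing [Bi] proved that chainable continua embed in the plane. We need a Borel version of this.

**Lemma 7.1.** *There is a Borel map assigning to each chainable continuum $X\subseteq Q$ a homeomorphic copy of $X$ in $I^2$.*

*Proof.* For $e\in\operatorname{Homeo}(\mathbb R^2)$ and $p\in C(Q,\mathbb R)$, put $\phi_{e,p}(x)=e(p(x),0)$. Let $\mathcal F$ be an enumerated countable dense subset of the set of all such maps, in the uniform metric.

We first show that, given $\phi=\phi_{e,p}$, a chainable $X$ and $\varepsilon>0$, some member of $\mathcal F$ is an $\varepsilon$-map on $X$ and differs from $\phi$ by less than $\varepsilon$ on $X$.

Take a small $\delta<\varepsilon$, and $p'\in C(Q,\mathbb R)$ whose restriction to $X$ is a $\delta$-map. Then $p$ has small oscillation on the fibres of $p'|_X$, and hence on the preimages in $X$ of sufficiently short intervals. A partition of unity gives a continuous $g:\mathbb R\to\mathbb R$ with $gp'$ close to $p$ on $X$. For $\eta>0$, the map
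$$e'(t,u)=e(g(t)+u,\ \eta t)$$
is a homeomorphism of the plane. If $\delta$ and then $\eta$ are small enough, $\phi_{e',p'}=e(gp',\eta p')$ has both required properties. They are open conditions, so some member of $\mathcal F$ has them too.

Now fix $\phi_0\in\mathcal F$ and put $\varepsilon_0=1$. Given $X$, make the following choices recursively.

* Let $\phi_{n+1}$ be the first member of $\mathcal F$ that is an $\varepsilon_n$-map on $X$ and differs from $\phi_n$ by less than $\varepsilon_n$ on $X$.
* Let $\varepsilon_{n+1}$ be the largest number of the form $2^{-j}\le\varepsilon_n/2$ such that $|\phi_{n+1}(x)-\phi_{n+1}(x')|>4\varepsilon_{n+1}$ whenever $x,x'\in X$ are at distance at least $\varepsilon_n$.

The maps $\phi_n|_X$ converge uniformly. The limit is within $2\varepsilon_{n+1}$ of $\phi_{n+1}|_X$ for every $n$, so it is injective. Each condition being tested is open in $X$, so the choices are Borel. Hence the image $\lim_n\phi_n(X)$ is a Borel function of $X$. Finally, identify $\mathbb R^2$ with $(0,1)^2$. ∎

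**Proof of Theorem A.** By Theorem C, there is a continuous surjective homomorphism $\theta:H\to\operatorname{Homeo}(Q)$. Since $Q$ is homogeneous, $H$ acts transitively on $Q$ through $\theta$. By Effros's theorem, the orbit map $o:H\to Q$, $o(h)=\theta(h)(\bar0)$, is an open surjection.

For $K\in K(Q)$, put $A_K=o^{-1}(K)\in\operatorname{Cl}(H)$. The map $K\mapsto A_K$ is injective and satisfies $hA_K=A_{\theta(h)K}$. It is Borel, since $A_K$ meets an open set $O$ exactly when $K$ meets the open set $o(O)$.

By Proposition 6.1, the map $K\mapsto X_{A_K}$ is a Borel reduction of the orbit relation of $\operatorname{Homeo}(Q)$ on $K(Q)$ to homeomorphism of chainable continua. That orbit relation is universal. Identify $Q\times Q\times I$ with $Q$ and apply Lemma 7.1. ∎

**Proof of Corollary B.** Parts 1 and 2 are immediate from Theorem A.

For part 3, Krupski and Vejnar [KV] proved that homeomorphism of compacta of dimension at most $n$ is Borel bireducible with homeomorphism of $LC^{n-1}$ continua of dimension at most $n$. Take $n=1$ and use part 1.

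For part 4, we use Klee's trick [Kl]. Let $h:K\to K'$ be a homeomorphism between plane compacta. Choose bounded continuous maps $u,v,w:\mathbb R^2\to\mathbb R^2$ with $u=h$ on $K$, $v=\mathrm{id}-h^{-1}$ on $K'$, and $w=\mathrm{id}$ on $K'$. Apply in turn the following homeomorphisms of $\mathbb R^2\times\mathbb R^2$:
$$(x,y)\mapsto(x,y+u(x)),\qquad (x,y)\mapsto(x+v(y),y),\qquad (x,y)\mapsto(x,y-w(x)).$$
Their composite sends $(x,0)$ to $(hx,0)$ for $x\in K$, and it is at bounded distance from the identity. So for $n\ge4$, the map $h$ extends to a homeomorphism of the radial compactification $\mathbb B^n\cong I^n$ of $\mathbb R^n$. The inclusion $\mathbb R^2\subseteq\mathbb B^n$ is therefore the required reduction.

For part 5, we follow the construction of [KV], with $\mathbb B^4$ in place of the Hilbert cube. A chainable plane continuum $X$ is nowhere dense. Let $D_n$ be the first finite set of rational points of the plane that is disjoint from $X$ and at Hausdorff distance less than $1/n$ from $X$. Put $D=\bigcup_nD_n$ and
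$$W_X=(\mathbb B^4\times\{0\})\cup\bigcup_{n\ge1}\big(D_n\times[0,1/n]\big)\subseteq\mathbb B^4\times I\cong I^5 .$$
The map $X\mapsto W_X$ is Borel. The space $W_X$ is a ball with a null sequence of disjoint segments attached. It admits arbitrarily small deformations into the ball with finitely many of these segments, which is an absolute retract. By Krasinkiewicz's criterion, as stated in [KV], $W_X$ is an absolute retract.

The set $D$ is a dense set of isolated points of the compactum $X\cup D$. So every homeomorphism $X\to X'$ extends to a homeomorphism $X\cup D\to X'\cup D'$ [Z, Proposition 1]. It extends further to $\mathbb B^4$ by the proof of part 4, and then linearly over the segments. Thus $W_X\cong W_{X'}$.

Conversely, the ball is the closure of the set of points at which $W_X$ is locally homeomorphic to $\mathbb R^4$. The set $D$ consists of the boundary points of the components of the complement of the ball. Finally, $X$ is the set of accumulation points of $D$. Hence $W_X\cong W_{X'}$ implies $X\cong X'$. ∎

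The arguments above do not decide the complexity for homogeneous continua, for locally connected plane continua, or for ambient equivalence in $I^2$ and $I^3$.
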